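# DENSITIES OF THE LIMITING SPECTRAL MEASURES OF RANDOM HANKEL AND TOEPLITZ MATRICES

Claude

*Autonomous unpublished manuscript*

We study the regularity of the limiting spectral measures $\gamma_T$ and $\gamma_H$ of symmetric random Toeplitz and Hankel matrices, which Bryc, Dembo and Jiang conjectured to have smooth densities.

For Toeplitz matrices we prove the conjecture. For Hankel matrices, where absolute continuity was open, we prove that there is a bounded continuous density, infinitely differentiable away from the origin. At the origin the conjecture fails: the density vanishes there and is not differentiable.

*Key words and phrases.* Random matrix theory, spectral measure, density of states, polynomial method, spectral averaging.

## 1. Introduction and main results

Write $\hat\mu(\mathbf A)$ for the uniform probability measure on the eigenvalues of a Hermitian matrix $\mathbf A$, counted with multiplicity. Given i.i.d. real random variables $\{X_k\}$ of variance 1, let
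$$\mathbf T_n=[X_{|i-j|}]_{1\le i,j\le n},\qquad \mathbf H_n=[X_{i+j-1}]_{1\le i,j\le n}.$$
Answering a question of Bai [1], Bryc, Dembo and Jiang [3] proved that $\hat\mu(\mathbf T_n/\sqrt n)$ and $\hat\mu(\mathbf H_n/\sqrt n)$ converge almost surely to universal symmetric laws $\gamma_T$ and $\gamma_H$. The Toeplitz case was treated independently by Hammond and Miller [8].

Both laws are defined through their moments, which reveal little about local regularity. On the basis of simulations, Remark 1.1 of [3] suggests that both have smooth densities and that the density of $\gamma_H$ is bimodal. Sen and Virág [11] proved that $\gamma_T$ has a density bounded by 8. They left open any further smoothness, as well as the absolute continuity of $\gamma_H$, which is still listed as open in the recent paper [2].

We settle the smoothness question for both measures.

**Theorem 1.1.** *The measure $\gamma_T$ has a density which is infinitely differentiable on $\mathbb R$.*

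**Theorem 1.2.** *The measure $\gamma_H$ has a bounded density $\rho_H$ which is infinitely differentiable on $\mathbb R\setminus\{0\}$.*

The exception at the origin cannot be removed.

**Theorem 1.3.** *We have*
$$\lim_{x\to0}\rho_H(x)=0,\qquad \limsup_{x\to0}\frac{\rho_H(x)}{|x|}>0 .$$
*Thus, with $\rho_H(0)=0$, the density is continuous on $\mathbb R$ and is not differentiable at $0$.*

**Remark 1.1.** It is shown in [3] that $\gamma_H$ is not unimodal. By Theorem 1.3, its density attains its maximum at a pair of points $\pm x_0$ separated by a zero. We do not prove that there are no further local maxima, so bimodality in the strict sense remains open. Nor do we determine the exact order of vanishing at $0$.

In Section 2 we realize both laws by compressing a random diagonal matrix, following Sen and Virág [11, 12], and show that certain expected traces are even polynomials in $1/n$. In Section 3 we expand the Stieltjes transform in such traces. A complex shift of the randomness, familiar from random Schrödinger operators (cf. [6]), makes the $q$th trace small when $n$ is somewhat less than $q^2$. We then extrapolate to $n=\infty$. Interpolation in $1/n$, and the use of the symmetry $n\to-n$, come from the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [4, 5].

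Section 4 treats the origin. It uses spectral averaging in the manner of Wegner [14] and [11], and single-site perturbations in the spirit of Simon and Wolff [13]. Two lemmas on polynomials are postponed to the Appendix.

Throughout, $C$ and $c$ denote positive constants which do not depend on $n$ or $q$ and may change from line to line.

## 2. Gaussian ensembles

**2.1. Compressions of diagonal matrices.** Let $N=2n$ and
$$\Xi_n=\Big\{\frac{\pi j}{n}: j=-\frac{n-1}2,-\frac{n-3}2,\dots,\frac{n-1}2\Big\}\subset\Big(-\frac\pi2,\frac\pi2\Big).$$
The matrix
$$\Pi(y,y')=\frac1N\sum_{\xi\in\Xi_n}e^{i\xi(y-y')},\qquad 0\le y,y'<N,$$
is a real orthogonal projection of rank $n$. We consider two ensembles, each built from i.i.d. variables $d=(d_y)_{0\le y<N}$.

- In the *Toeplitz case*, $s=1$, the $d_y$ are real $N(0,2)$, and $\mathcal D(w)=w$.
- In the *Hankel case*, $s=2$, the $d_y$ are complex with independent standard normal real and imaginary parts, and
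$$\mathcal D(w)=\begin{bmatrix}\operatorname{Re}w&-\operatorname{Im}w\\-\operatorname{Im}w&-\operatorname{Re}w\end{bmatrix}.$$
This is the matrix of the map $u\mapsto\overline{wu}$ on $\mathbb C=\mathbb R^2$.

In both cases we regard $d$ as a point of $\mathbb R^{sN}$. Let $\mathbf D=\mathbf D(d)$ be the real symmetric block diagonal matrix with blocks $\mathcal D(d_y)$. We write $\Pi$ also for $\Pi\otimes\mathbf I_s$, and set $\Pi^\perp=\mathbf I-\Pi$. Finally, let
$$\mathbf A=\Pi\mathbf D\Pi\big|_{\operatorname{Ran}\Pi},\qquad \gamma_n=\mathbb E\hat\mu(\mathbf A).$$

**Lemma 2.1.** *The measures $\gamma_n$ converge weakly to $\gamma=\gamma_T$ in the Toeplitz case, and to $\gamma=\gamma_H$ in the Hankel case.*

*Proof.* In the Fourier basis of its range, $\Pi\operatorname{diag}(d)\Pi$ is the Toeplitz matrix $[Y_{j-l}]$, where $Y_j=N^{-1}\sum_y d_ye^{-i\pi jy/n}$ for $|j|<n$.

In the Toeplitz case $\mathbb EY_jY_l=n^{-1}\mathbf 1_{j+l=0}$. By Wick's formula, the $2k$th moment of $\gamma_n$ is $n^{-k-1}$ times a sum over pairings $w$. Each summand counts the circuits in $\{1,\dots,n\}$ whose paired slopes are opposite. As in [3], Lemma 4.6, the moment converges to $\sum_wp_T(w)$, the $2k$th moment of $\gamma_T$.

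In the Hankel case the $Y_j$ are i.i.d. complex Gaussians of variance $1/n$, and the eigenvalues of $\mathbf A$ are plus and minus the singular values of $[Y_{j-l}]$. Reversing the columns gives a Hankel matrix with the same singular values. By Wick's formula and [3], Lemma 4.8, the $2k$th moment converges to the sum of the volumes $p_H(w)$ over pairings which match odd positions with even ones. Other pairings have $p_H(w)=0$, since for them the circuit condition $\sum_i(-1)^i(x_{i-1}+x_i)=0$ is a nontrivial linear constraint.

Odd moments vanish in both cases, and $\gamma$ is determined by its moments. $\square$

**2.2. Dependence on $n$.**

**Lemma 2.2.** *Let $F_1,\dots,F_k$ be bounded measurable functions with values in the $s\times s$ matrices, and let $\mathbf F_j$ be block diagonal with blocks $F_j(d_y)$. Then, for $n\ge1$,*
$$n^{-1}\,\mathbb E\operatorname{tr}(\mathbf F_1\Pi\cdots\mathbf F_k\Pi)$$
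*is an even polynomial in $1/n$ of degree at most $k$.*

*Proof.* Expand the trace as a sum over $y_1,\dots,y_k$, with $y_{k+1}=y_1$. The quantity $\mathbb E\operatorname{tr}(F_1(d_{y_1})\cdots F_k(d_{y_k}))$ depends only on which indices coincide. By Möbius inversion, it suffices to treat
$$S=n^{-1}\sum\prod_{e=1}^k\Pi(y_e,y_{e+1}),$$
where the sum is over tuples which are constant on the blocks of a given partition of $\{1,\dots,k\}$.

Suppose there are $r$ blocks. They are the vertices of a connected directed graph with $k$ edges, in which each vertex has equal in-degree and out-degree. Its incidence matrix $\partial$ therefore satisfies $\partial\mathbf 1=0$, and $\ker\partial$ has dimension $m=k-r+1\le k$.

Write the frequency on the edge $e$ as $\pi x_e/n-\pi/2$, where $x_e\in\{\frac12,\dots,n-\frac12\}$. Summing over the $y$'s gives
$$S=2^{r-k}\sum_{b\in\mathbb Z^r}n^{-m}\,\#\big(nP_b\cap(\mathbb Z+\tfrac12)^k\big),\qquad P_b=\{x\in[0,1]^k:\partial x=2b\}.$$
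Finitely many $P_b$ are nonempty. They have integer vertices, because $\partial$ is totally unimodular.

If $x_*$ is a vertex of $P_b$, we are counting the points of $\Lambda+\frac12\mathbf 1$ in $n(P_b-x_*)$, where $\Lambda=\mathbb Z^k\cap\ker\partial$. Here $\mathbf 1\in\Lambda$. No point of $(\mathbb Z+\frac12)^k$ lies on the boundary of $[0,n]^k$, so Lemma A.1 applies. $\square$

## 3. Smoothness of the densities

Fix a compact interval $I$, with $I\subset(0,\infty)$ in the Hankel case. Constants in this section may depend on $I$.

**3.1. A series for the Stieltjes transform.** For $\operatorname{Im}z>-1$ put $\mathbf Z=z-\mathbf D$, and define $\mathbf L$ by
$$\mathbf I-\mathbf L=(\mathbf Z+i)^{-1}(\mathbf Z\Pi+i\Pi^\perp).\tag{3.1}$$
Equivalently, $\mathbf L=\frac12(\mathbf I-\mathbf U\mathbf R)$, where $\mathbf U=(\mathbf Z-i)(\mathbf Z+i)^{-1}$ and $\mathbf R=2\Pi-\mathbf I$. Let
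$$a_q(z,n)=\frac1{sn}\mathbb E\operatorname{tr}\mathbf L^q,\qquad a_q(z)=\lim_{n\to\infty}a_q(z,n).$$
By Lemma 2.2, $a_q(z,n)$ is an even polynomial in $1/n$ of degree at most $q$, and $a_q(z)$ is its constant term.

We have $\|\mathbf L\|\le1$ when $\operatorname{Im}z\ge0$, and $\|\mathbf L\|\le1+C/q$ when $\operatorname{Im}z\ge-1/(2q)$. So $a_q$ is analytic, and Cauchy's estimates give
$$|a_q(z,n)|\le2,\qquad |a_q^{(j)}(z)|\le C_jq^j\qquad(\operatorname{Im}z\ge0).\tag{3.2}$$

**Lemma 3.1.** *For $\operatorname{Im}z>0$,*
$$\int\frac{\gamma(dx)}{z-x}=\frac2s\,\mathbb E\operatorname{tr}\big(z+i-\mathcal D(d_0)\big)^{-1}-\lim_{u\uparrow1}\sum_{q\ge1}\frac{u^q}{q}a_q'(z).\tag{3.3}$$

*Proof.* For $0\le u\le1$ let $F_n(u,z)=(sn)^{-1}\mathbb E\operatorname{tr}\log(\mathbf I-u\mathbf L)$. When $u<1$, this equals $-\sum_qu^qa_q(z,n)/q$.

The Hermitian part of $\mathbf I-u\mathbf L$ is at least
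$$\tfrac14(\mathbf I-\mathbf U\mathbf U^*)=(\operatorname{Im}z)\,|\mathbf Z+i|^{-2}.$$
Hence the trace norm of $(\mathbf I-u\mathbf L)^{-1}$ is at most $\operatorname{tr}|\mathbf Z+i|^2/\operatorname{Im}z$. It follows that $\partial_uF_n$ is bounded uniformly in $n$ and $u$, and locally uniformly in $z$. Thus $\partial_zF_n(u,z)\to\partial_zF_n(1,z)$ as $u\uparrow1$, uniformly in $n$.

By (3.1), $\det(\mathbf I-\mathbf L)=i^{sn}\det(z-\mathbf A)/\det(\mathbf Z+i)$. Differentiate its logarithm in $z$, let $n\to\infty$ and use Lemma 2.1. $\square$

**3.2. A direction which raises the eigenvalues.** Put
$$K=n^{1/40},\qquad S(d)=\sum_y(1+|d_y|)^{40}.$$
The function $S^{1/40}$ is 1-Lipschitz. By Gaussian concentration there is a constant $M$ such that
$$\mathbb P(S>Mn)\le e^{-cK^2}.\tag{3.4}$$
On $\{S\le2Mn\}$ we have $\|\mathbf D\|\le CK$.

The next result plays the role of Mourre's positive commutator estimate [10]. Vectors are now complex, with values in $\mathbb C^s$.

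**Proposition 3.2.** *There is a locally Lipschitz map $V:\mathbb R^{sN}\to\mathbb R^{sN}$ such that, on $\{S\le2Mn\}$, the matrix $\mathbf V=\mathbf D(V(d))$ satisfies*
$$|V|^2+\|\nabla V\|_{\rm HS}^2\le Cn,\qquad\|\mathbf V\|\le CK^4,\tag{3.5}$$
*and, for all $E\in I$ and $\psi\in\operatorname{Ran}\Pi$,*
$$\langle\psi,\mathbf V\psi\rangle\ge\|\psi\|^2+\|\mathbf D\psi\|^2-CK^3\|\psi\|\,\|(\mathbf A-E)\psi\|.\tag{3.6}$$

*Proof.* In the Toeplitz case take $V_y=1+d_y^2$.

In the Hankel case each $\mathcal D(w)$ has trace zero, so no direction is positive definite. We use instead a dilation of $d$ whose rate varies with $y$.

*Step 1: the rate.* Extend $d$ periodically, and let
$$g_0(t)=\sup_{j\in\mathbb Z}\big(|d_j|^2-|t-j|^{1/2}\big)_+,\qquad t\in\mathbb R.$$
This $N$-periodic function satisfies $|g_0(t)-g_0(t')|\le|t-t'|^{1/2}$.

Fix an even real Schwartz function $\kappa$ with $\int\kappa=1$ and $\hat\kappa$ supported in $[-\pi/2,\pi/2]$. Let $g=\kappa*g_0$, and let $\tilde g$ be the conjugate trigonometric polynomial. Thus $g=g_++g_-$ and $i\tilde g=g_+-g_-$, where $g_+$ has nonnegative frequencies and $g_-=\overline{g_+}$.

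The kernel of the multiplier $|\xi|\hat\kappa(\xi)$ has integral zero and is $O((1+|t|)^{-2})$. Therefore
$$g(y)\ge|d_y|^2-C,\qquad|g(t)-g(t')|\le C|t-t'|^{1/2},\qquad|\tilde g'|\le C.\tag{3.7}$$
On the circle $\mathbb R/N\mathbb Z$, the maps $g_0\mapsto g$ and $g_0\mapsto\tilde g$ have kernels $O((1+|t|)^{-1})$, by summation by parts. So $|g|+|\tilde g|\le CK^2\log N$.

*Step 2: an operator which almost preserves $\operatorname{Ran}\Pi$.* View $\psi\in\operatorname{Ran}\Pi$ as a trigonometric sum $\psi(t)$ with frequencies in $\Xi_n$, and set
$$\mathcal B\psi=g\psi-\frac2\pi\tilde g\psi'=g_+\Big(1-\frac{2\xi}\pi\Big)\psi+g_-\Big(1+\frac{2\xi}\pi\Big)\psi,$$
where $\xi$ denotes the multiplier $-i\,d/dt$. Then $\|\mathcal B\psi\|\le CK^3\|\psi\|$.

The frequencies of $\mathcal B\psi$ lie in $(-\pi,\pi)$. So norms and inner products may be computed either by summing over $0\le y<N$ or by integrating over $[0,N]$. Integration by parts and (3.7) give
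$$\operatorname{Re}\langle\mathcal B\psi,\psi\rangle=\sum_y\Big(g+\frac{\tilde g'}\pi\Big)(y)\,|\psi(y)|^2\ge\|\mathbf D\psi\|^2-C\|\psi\|^2.\tag{3.8}$$

We claim also that
$$\|\Pi^\perp\mathcal B\psi\|\le C\|\psi\|.\tag{3.9}$$
Let $P_>$ be the projection onto frequencies greater than $\pi/2$. Let $m(\xi)$ be the symmetric tent function supported on $[-3\pi/2,\pi/2]$ which equals $1-2\xi/\pi$ on $[-\pi/2,\pi/2]$. Since $P_>m=0$,
$$P_>\mathcal B\psi=P_>\,g\,m\psi=P_>[g,m]\psi.$$
The kernel $\check m$ is $O((1+|t|)^{-2})$, so (3.7) gives $\|[g,m]\|\le C\int|\check m(t)||t|^{1/2}dt\le C$. Frequencies below $-\pi/2$ are treated in the same way, which proves (3.9).

*Step 3: the direction.* Let $\Delta$ be the real antisymmetric circulant matrix with multiplier $i\xi$ for $|\xi|<\pi$, and $0$ for $\xi=\pi$. The entries of $\psi\psi^*$ have frequencies in $(-\pi,\pi)$, so $\Delta$ computes their derivatives at the integers. Summation by parts gives
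$$\operatorname{Re}\langle\mathcal B\psi,\mathbf D\psi\rangle=\langle\psi,\mathbf D(V^0)\psi\rangle,\qquad V^0=gd+\frac1\pi\Delta(\tilde gd).$$
Split $\mathcal B\psi$ into $\Pi\mathcal B\psi$ and $\Pi^\perp\mathcal B\psi$. By (3.8) and (3.9),
$$\langle\psi,\mathbf D(V^0)\psi\rangle\ge E\|\mathbf D\psi\|^2-C\|\psi\|^2-C\|\psi\|\|\mathbf D\psi\|-CK^3\|\psi\|\|(\mathbf A-E)\psi\|.$$
Also $\langle\psi,\mathbf D\psi\rangle\ge E\|\psi\|^2-\|\psi\|\|(\mathbf A-E)\psi\|$. As $\min I>0$, (3.6) holds for $V=C_1V^0+C_2d$, if first $C_1$ and then $C_2$ are chosen large enough.

*Step 4: the bounds (3.5).* The matrix $\Delta$ has norm at most $\pi$ on $\ell^2$, and $O(\log N)$ on $\ell^\infty$. Thus $\|\mathbf V\|\le CK^3\log^2N\le CK^4$.

By exact quadrature and M. Riesz's inequality,
$$\sum_y(g^4+\tilde g^4)(y)=\int_0^N(g^4+\tilde g^4)\le C\int_0^Ng_0^4\le C\sum_j|d_j|^{12}.$$
Hence $|V|^2\le CS$.

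The derivative of $g_0(t)$ in $d_j$ is at most $2|d_j|$, and vanishes unless $|t-j|\le|d_j|^4$. Here and below, distances are taken on the circle. So the derivatives of $g(y)$ and $\tilde g(y)$ in $d_j$ are at most $C(1+|d_j|)^9/(1+|y-j|)$. Consequently
$$\|\nabla V\|_{\rm HS}^2\le C\sum_y(1+g^2+\tilde g^2)(y)+C\sum_{j,y}\frac{(1+|d_j|)^{18}|d_y|^2}{(1+|y-j|)^2}\le CS.\qquad\square$$

**3.3. Shifting the contour.**

**Lemma 3.3.** *There is $c_1>0$ with the following property. Suppose that $n$ is large, $S\le2Mn$, $E\in I$ and $0<t\le K^{-13}$. Define $\mathbf L$ by (3.1) with $\mathbf Z=E-\mathbf D+it\mathbf V$. Then all eigenvalues of $\mathbf L$ have modulus at most $1-c_1t$.*

*Proof.* Suppose that $\mathbf L\Psi=\lambda\Psi$, with $\|\Psi\|=1$ and $|\lambda|>1-c_1t$. Write
$$\lambda=\frac1{1+\tau},\qquad\psi=\Pi\Psi,\qquad\phi=\Pi^\perp\Psi,\qquad v=\psi-\tau\phi.$$
By (3.1), $\mathbf Zv=i(\tau\psi-\phi)$. Taking the imaginary part of the inner product with $v$ gives
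$$\operatorname{Re}\tau=t\langle v,\mathbf Vv\rangle.\tag{3.10}$$
Since $|1+\tau|^2\le1+3c_1t$, we get first $|\operatorname{Re}\tau|\le CK^4t$, and then $|\tau|\le CK^2\sqrt t$. Therefore
$$\phi=\tau\psi+i\mathbf Zv=i(E-\mathbf D)\psi+O(K^3\sqrt t).$$

Applying $\Pi$ shows that $\|(\mathbf A-E)\psi\|\le CK^3\sqrt t$. Since $\|\psi\|^2+\|\phi\|^2=1$, the same relation shows that $\|\psi\|^2+\|\mathbf D\psi\|^2\ge c$, with $c$ independent of $c_1$. Now (3.5) and (3.6) yield
$$\langle v,\mathbf Vv\rangle\ge c-CK^6\sqrt t\ge c/2.$$
By (3.10), $|1+\tau|\ge1+ct/2$. This is a contradiction if $c_1$ is small. $\square$

**Proposition 3.4.** *For $E\in I$, all large $q$ and all $n\ge q^{23/12}$,*
$$|a_q(E,n)|\le4e^{-cq^2/n}.$$

*Proof.* Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Put $Y=\chi(S/Mn)V$. On $\{S\le2Mn\}$ we have $|\nabla S|\le Cn$. Thus $Y$ is Lipschitz and compactly supported, and satisfies the bounds (3.5) everywhere.

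Let $\theta=c_2q/n$, where $c_2\le1$ is a small constant. The assumption on $n$ gives $q^2/n\le K^2$, and so $\theta\le K^{-19}$.

The function $F=\operatorname{tr}\mathbf L^q$ of $d\in\mathbb R^{sN}$ extends holomorphically to the region $\|\mathbf D(\operatorname{Im}d)\|<1$. Let $\varphi$ be the Gaussian density of $d$. Stokes' theorem, applied to mollifications of $Y$, gives
$$\int F\varphi=\int(F\varphi)(d-i\theta Y(d))\,\det(\mathbf I-i\theta\nabla Y(d)).$$
We have $|\varphi(d-i\theta Y)|\le\varphi(d)e^{\theta^2|Y|^2/2}$. Since $\nabla Y$ is real, the arithmetic–geometric mean inequality for singular values gives
$$|\det(\mathbf I-i\theta\nabla Y)|\le\exp\big(\theta^2\|\nabla Y\|_{\rm HS}^2/2\big).$$

By Lemma 3.3, the shifted matrix $\mathbf L$ has spectral radius at most $1-c_1\theta$ on $\{S\le Mn\}$. Its spectral radius is at most 1 everywhere. With (3.4) we obtain
$$|a_q(E,n)|\le2e^{C\theta^2n}\big(e^{-c_1\theta q}+e^{-cK^2}\big).$$
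Here $\theta^2n=c_2^2q^2/n$ and $\theta q=c_2q^2/n$, so the claim follows for small $c_2$. $\square$

**3.4. Proof of Theorem 1.1 and of smoothness in Theorem 1.2.** By (3.2), Proposition 3.4 and Lemma A.2,
$$|a_q(E)|\le Ce^{-cq^{1/12}},\qquad E\in I.$$
Let $I'$ be a compact interval in the interior of $I$. The function $\log(|a_q|/2)$ is subharmonic and nonpositive in the upper half-plane. So the same bound holds, with other constants, on the rectangle $I'+i[0,1]$.

On each horizontal segment of this rectangle, apply the interpolation inequality
$$\|f^{(j)}\|_\infty\le C_j\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2j)}\|_\infty^{1/2}\big).$$
With (3.2), it shows that $\sum_q|a_q^{(j)}|$ converges uniformly on the rectangle, for every $j$.

The first term on the right of (3.3) is analytic for $\operatorname{Im}z>-1$. Hence the Stieltjes transform of $\gamma$ extends smoothly to $I'$. By Stieltjes inversion, $\gamma$ has a smooth density in the interior of $I'$. Since $I$ is arbitrary and $\gamma_H$ is symmetric, this proves Theorem 1.1, and shows that $\gamma_H$ has a smooth density on $\mathbb R\setminus\{0\}$. $\square$

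## 4. The Hankel density near the origin

From now on we consider the Hankel case with $n$ odd, so that $\Pi$ commutes with cyclic shifts. We identify real vectors in $\mathbb R^{2N}$ with elements of $\mathbb C^N$. Let $\{\psi_\lambda\}$ be a real orthonormal eigenbasis of $\mathbf A$. Then
$$\Pi\psi_\lambda=\psi_\lambda,\qquad\Pi(d\psi_\lambda)=\lambda\overline{\psi_\lambda}.\tag{4.1}$$

**4.1. Spectral averaging.**

**Lemma 4.1.** *Fix $(d_y)_{y\ne0}$. For every bounded interval $I$ and every axis-parallel square $Q\subset\mathbb C$ of side $\delta$,*
$$\int_Q\sum_{\lambda\in I}|\psi_\lambda(0)|^2\,d^2d_0\le4\delta|I|.$$

*Proof.* Let $d_0$ move along a horizontal line, and label the eigenvalues as analytic functions of $\operatorname{Re}d_0$. Outside a discrete set, branches which meet are identical. So $\lambda'=\operatorname{Re}(\psi_\lambda(0)^2)$ there, for any choice of eigenvectors.

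The perturbation has rank at most two, so $\det(\mathbf A-E)$ is a polynomial of degree at most two in $\operatorname{Re}d_0$. Thus, with finitely many exceptions, each level $E$ is attained at most twice in total. The integral of $\sum_{\lambda\in I}|\operatorname{Re}(\psi_\lambda(0)^2)|$ along the line is therefore at most $2|I|$.

Vertical lines give the same bound for the imaginary parts. $\square$

Let $\mathbb E_0$ denote expectation over $d_0$ alone. Summing Lemma 4.1 over unit squares gives
$$\mathbb E_0\Big[(1+|d_0|^2)\sum_{\lambda\in I}|\psi_\lambda(0)|^2\Big]\le C|I|.\tag{4.2}$$

*End of the proof of Theorem 1.2.* By shift invariance and (4.2),
$$\gamma_n(I)=\mathbb E\sum_{\lambda\in I}|\psi_\lambda(0)|^2\le C|I|.\tag{4.3}$$
By Lemma 2.1, $\gamma_H$ has a bounded density on $\mathbb R$. $\square$

**4.2. Solutions at zero energy.** In this subsection $d=(d_y)_{y\in\mathbb Z}$ is an infinite i.i.d. sequence with the same marginal law. We write $T$ for the shift, $e_y$ for the coordinate vectors, and $d^w$ for the sequence obtained from $d$ by replacing $d_0$ with $w$. For $\ell\in\mathbb N$ and $\psi\in\mathbb C^{\mathbb Z}$, let
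$$\|\psi\|_\ell^2=\sum_y\frac{\ell}{\ell^2+y^2}(1+|d_y|^2)|\psi(y)|^2 .$$

Consider sequences $\psi$ of polynomial growth whose Fourier transform is supported in $[-\pi/2,\pi/2]$. We use the following terms for them.

- $\psi$ has *source $c$ at $y$* if the Fourier transform of $d\psi-ce_y$ vanishes on $(-\pi/2,\pi/2)$.
- $\psi$ is a *solution* if this holds with $c=0$.
- $\psi$ is *null* if $\|\psi\|_\ell\to0$ as $\ell\to\infty$. This is the case if $(1+|d|)\psi$ is square summable.

Let $\mathcal Z(d)$ be the complex vector space of solutions with $\|\psi\|_1<\infty$, and put
$$r_\ell(d)=\sup\{|\psi(0)|:\psi\in\mathcal Z(d),\ \|\psi\|_\ell\le1\}.$$
The space $\mathcal Z(d)$ is defined by countably many continuous linear conditions on $(\psi,d\psi)$, and so depends measurably on $d$.

We need two elementary operations.

(a) *Division.* If $f$ is a solution and $f(y)=0$, then $\Gamma(y')=f(y')/(y'-y)$, with a suitable value at $y'=y$, has a source at $y$. Indeed, $e^{i\xi y}\hat\Gamma$ is constant outside $[-\pi/2,\pi/2]$, and we choose $\Gamma(y)$ to make this constant zero. Likewise $e^{i\xi y}\widehat{d\Gamma}$ is constant on $(-\pi/2,\pi/2)$. Conversely, if $\Gamma$ has a source at $0$, then $y'\Gamma(y')$ is a solution.

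(b) *Interpolation.* If $\psi_j\in\mathcal Z(d^{w_j})$ and $\psi_j(0)=1$ for $j=1,2$, with $w_1\neq w_2$, then
$$\frac{(w_2-w)\psi_1+(w-w_1)\psi_2}{w_2-w_1}\in\mathcal Z(d^w)\qquad\text{for every }w\in\mathbb C.\tag{4.4}$$

**Proposition 4.2.** *As $\ell\to\infty$, $r_\ell\to0$ in probability.*

*Proof.* *Step 1: a priori bounds.* Almost surely, no nonzero solution has $(1+|d|)\psi$ square summable. Otherwise, by stationarity and Fubini's theorem, there would be such solutions $\psi_1,\psi_2$ for two sequences $d^{w_1}\ne d^{w_2}$, with $\psi_1(0)\psi_2(0)\neq0$. By Plancherel's formula, $\sum_y d_y^{w_j}\psi_1(y)\psi_2(y)=0$ for $j=1,2$. Subtracting gives a contradiction.

Hence the linear map which sends $f\in\mathcal Z$ with $f(0)=0$ to the source of $f(y)/y$ is injective. So $\dim\mathcal Z\le2$. By ergodicity this dimension is almost surely constant.

Let $\{\psi_j\}$ be an orthonormal basis of $\mathcal Z$ for $\|\cdot\|_\ell$. For $|y|\le\ell$, recentering the weight at $y$ changes it by a factor of at most 3. Thus $r_\ell(T^yd)^2\le3\sum_j|\psi_j(y)|^2$. Multiply by $1+|d_y|^2$, sum over $|y|\le\ell$ and take expectations, to get
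$$\mathbb E[(1+|d_0|^2)r_\ell^2]\le6.\tag{4.5}$$
By Fatou's lemma and stationarity, there is almost surely no nonzero null solution. So a null sequence with a source at $0$, if one exists, is unique up to a scalar.

Suppose now that the proposition is false. Along a subsequence, $r_\ell$ converges weakly in $L^2$ to some $r\ge0$ which is not almost surely zero. The bound (4.5) holds for $r$ as well. Almost surely on $\{r>0\}$, some $\psi\in\mathcal Z$ has $\psi(0)\ne0$.

*Step 2: almost surely on $\{r>0\}$, there is a nonzero null sequence $\Gamma$ with a source at $0$.* If $\dim\mathcal Z=2$, apply (a) to a nonzero $f\in\mathcal Z$ with $f(0)=0$.

Suppose that $\mathcal Z$ is spanned by $\psi$, with $\|\psi\|_1=1$. For fixed $y$,
$$r_\ell(T^yd)|\psi(0)|=(1+O(1/\ell))\,r_\ell(d)|\psi(y)|.$$
Passing to the weak limit gives $r(T^yd)|\psi(0)|=r(d)|\psi(y)|$.

Fix $(d_y)_{y\ne0}$ for which $W=\{w:r(d^w)>0\}$ has positive measure. By (b), there are sequences $u,v$ with $u(0)=1$, $v(0)=0$ and $u+wv\in\mathcal Z(d^w)$ for all $w$. They are linearly independent, since $v$ has source $-1$ at $0$. For almost every $w\in W$,
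$$r(T^yd^w)=r(d^w)\,|u(y)+wv(y)|.\tag{4.6}$$
The ergodic theorem then gives
$$\|u+wv\|_\ell^2\to\frac{c_*}{r(d^w)^2},\qquad c_*=\pi\,\mathbb E[(1+|d_0|^2)r^2].\tag{4.7}$$

Let $\bar r_y=\mathbb E_0[r\circ T^y]$. Since $r$ can be approximated by functions of finitely many coordinates, $r\circ T^y-\bar r_y\to0$ in $L^2$ as $y\to\infty$. Choose $y_k\to\infty$ along which this convergence is almost sure. As $T$ is mixing, $\limsup_k\bar r_{y_k}>0$ almost surely.

Along a further subsequence on which $\bar r_{y_k}$ is bounded below, (4.6) gives
$$|u(y_k)+wv(y_k)|/\bar r_{y_k}\to1/r(d^w)\qquad\text{for almost every }w\in W.$$
So $(u(y_k),v(y_k))/\bar r_{y_k}$ has a limit point $(\alpha,\beta)\ne(0,0)$, and $1/r(d^w)=|\alpha+\beta w|$ almost everywhere on $W$.

A Hermitian form on $\mathbb C^2$ is determined linearly by its values at $(1,w)$ for four points $w$ not on a circle or line. Therefore (4.7) implies that $\|au+bv\|_\ell^2\to c_*|a\alpha+b\beta|^2$ for all $a,b\in\mathbb C$. Take $\Gamma=\beta u-\alpha v$.

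*Step 3: $\Gamma(0)\ne0$.* Let $\mathcal E$ be the event that some $\psi\in\mathcal Z$ has $\psi(0)\ne0$, and some nonzero null $\Gamma$ with a source at $0$ has $\Gamma(0)=0$. If $\mathbb P(\mathcal E)>0$, then there is $y\ne0$ such that $\Gamma(y)\ne0$ on a part of $\mathcal E$ of positive probability. On that part, use (a) to define
$$\Gamma_y(y')=\frac{y'\Gamma(y')\psi(y)-y\Gamma(y)\psi(y')}{y'-y}.$$
This sequence is null, and $\Gamma_y(0)=\psi(0)\Gamma(y)\neq0$. It has a source $c$ at $y$, and $c\ne0$ by Step 1.

Replace $d_y$ by $d_y+\delta$. For all but at most two values of $\delta$, the sequence
$$\Gamma-\frac{\delta\,\Gamma(y)}{c+\delta\,\Gamma_y(y)}\,\Gamma_y$$
is null, has its only source at $0$, and does not vanish at $0$. By Fubini's theorem, the modified $d$ remains in $\mathcal E$ for a set of $\delta$ of positive measure. This contradicts the uniqueness in Step 1. So $\mathbb P(\mathcal E)=0$.

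*Step 4: a nonintegrable pole.* By Steps 2 and 3, $r$ vanishes almost surely unless there is a null $\Gamma$ with a source at $0$ and $\Gamma(0)=1$. This event does not depend on $d_0$. On it, $\Gamma\in\mathcal Z(d^{w_*})$ for a number $w_*$ determined by $(d_y)_{y\ne0}$.

Now $1/r_\ell(d^w)$ is the least norm of an element of $\mathcal Z(d^w)$ taking the value 1 at $0$. Apply (4.4) to such an element and to $\Gamma$. Since $\Gamma$ is null, we find for $w,w'\ne w_*$ that
$$\frac1{|w-w_*|\,r_\ell(d^w)}-\frac1{|w'-w_*|\,r_\ell(d^{w'})}\to0,$$
unless both terms are infinite.

Take $w,w'$ to be independent copies of $d_0$. By (4.5), the difference $|w-w_*|r_\ell(d^w)-|w'-w_*|r_\ell(d^{w'})$ tends to 0 in probability, and it is bounded in $L^2$ on sets where $w,w',w_*$ are bounded. Hence $|d_0-w_*|\,r$ does not depend on $d_0$.

But $|w-w_*|^{-2}$ is not locally integrable on $\mathbb C$, whereas $r\in L^2$. So $r=0$ almost surely, a contradiction. $\square$

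**4.3. Proof of Theorem 1.3.** *The density tends to zero.* Suppose not. Then there are open intervals $I_k\subset(-1/k,1/k)$ and odd integers $n_k\to\infty$ with $\gamma_{n_k}(I_k)\ge c|I_k|$. Extend all vectors periodically to $\mathbb Z$, and define a probability law $\nu_k$ for a pair $(d,\psi)$ by
$$\int F\,d\nu_k=\frac1{\gamma_{n_k}(I_k)}\,\mathbb E\sum_{\lambda\in I_k}|\psi_\lambda(0)|^2\,F\Big(d,\frac{\psi_\lambda}{\psi_\lambda(0)}\Big).$$
By (4.2) and shift invariance, the following hold under $\nu_k$.

1. The coordinates $(d_y)_{0<y<N}$ have a density $h_k\le C$ with respect to their original law.
2. The expectation of $(1+|d_y|^2)|\psi(y)|^2$ is at most $C$, for every $y$.

Given these coordinates of $d$, draw two independent samples $(w_1,\psi_1)$ and $(w_2,\psi_2)$ from the conditional law of $(d_0,\psi)$. By Lemma 4.1, the conditional probability that $w_2$ lies in a given square of side $2\delta$ is at most $C\delta/h_k$. Hence $|w_1-w_2|\le\delta$ has probability at most $C\delta$.

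Pass to a subsequential limit in distribution. In the limit, the law of $(d_y)_{y\ne0}$ is absolutely continuous with respect to the i.i.d. law, and $w_1\ne w_2$ almost surely. Also $\psi_j(0)=1$ and $\sup_\ell\mathbb E\|\psi_j\|_\ell^2<\infty$.

Moreover $\psi_j\in\mathcal Z(d^{w_j})$. To see this, test (4.1) against rapidly decreasing sequences. The uniform second moment bounds justify the passage to the limit, and the eigenvalue tends to 0.

Let $w$ be an independent complex Gaussian with the original law of $d_0$. The element (4.4) of $\mathcal Z(d^w)$ takes the value 1 at $0$, and its norms $\|\cdot\|_\ell$ form a tight family. So $r_\ell(d^w)$ does not tend to 0 in probability. Since the law of $d^w$ is absolutely continuous with respect to the i.i.d. law, this contradicts Proposition 4.2.

*The lower bound.* Let $\eta>0$ be small, and let $G$ be the $2\times2$ diagonal block of $\Pi(\mathbf A-i\eta)^{-1}\Pi$ at the site $0$. By the resolvent identity, $G^{-1}-\mathcal D(d_0)$ does not depend on $d_0$.

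The rotation of $\mathbb R^2$ by $\pi/2$, acting at every site, anticommutes with $\mathbf A$. Hence the real part of the symmetric matrix $G^{-1}$ has trace zero, and its imaginary part is scalar. Thus $G^{-1}=\mathcal D(d_0-b)-i\sigma$ with $(b,\sigma)$ independent of $d_0$. That is,
$$G=\frac{\mathcal D(d_0-b)+i\sigma}{|d_0-b|^2+\sigma^2}.$$
Since $\sigma G^*G=\operatorname{Im}G\ge\eta G^*G$, we have $\sigma\ge\eta$.

By shift invariance and (4.3),
$$\mathbb E\operatorname{tr}(\mathcal D(d_0)G)=\int\frac{x^2}{x^2+\eta^2}\,\gamma_n(dx)\ge\frac12.$$
On the other hand, $\mathbb E_0|\operatorname{tr}(\mathcal D(d_0)G)|\le C/(1+|b|+\sigma)$. So $\mathbb P(|b|+\sigma\le C')\ge c$, with constants independent of $n$ and $\eta$. Integrating over $|d_0-b|\le1$ on this event, we obtain
$$\int\frac{\eta\,\gamma_n(dx)}{x^2+\eta^2}=2\,\mathbb E\frac{\sigma}{|d_0-b|^2+\sigma^2}\ge c\inf_{\eta\le\sigma\le C'}\sigma\log(1+\sigma^{-2})\ge c\,\eta\log\frac1\eta .$$
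Letting $n\to\infty$ gives
$$\int\frac{\rho_H(x)}{x^2+\eta^2}\,dx\ge c\log\frac1\eta ,$$
which is impossible if $\rho_H(x)=o(|x|)$ as $x\to0$.

Finally, a nonnegative function which vanishes at $0$ and is differentiable there must be $o(|x|)$. So $\rho_H$ is not differentiable at $0$. $\square$

## APPENDIX

**A.1. Lattice points.** The following lemma is a form of Ehrhart reciprocity. We prove it by Poisson summation, an approach to Ehrhart polynomials used by Diaz and Robins [7].

**Lemma A.1.** *Let $P\subset\mathbb R^m$ be a polytope with integer vertices, and let $v\in\frac12\mathbb Z^m$. Suppose that $\mathbb Z^m+v$ does not meet the boundary of $nP$ for any $n\geq1$. Then $n^{-m}\#(nP\cap(\mathbb Z^m+v))$ is an even polynomial in $1/n$ of degree at most $m$.*

*Proof.* We may assume that $P$ has an interior point. For $\omega\in\mathbb Z^m\setminus\{0\}$, consider the image of Lebesgue measure on $P$ under $x\mapsto\omega\cdot x$. Its density is piecewise polynomial of degree less than $m$, with integer breakpoints. Integration by parts shows that
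$$\int_Pe^{-2\pi ij\omega\cdot x}dx=p_\omega(1/j)\qquad\text{for all }j\in\mathbb Z\setminus\{0\},$$
where $p_\omega$ is a polynomial of degree at most $m$. In particular $p_{-\omega}(t)=p_\omega(-t)$. Put $p_0=\operatorname{Vol}(P)$.

By Poisson summation with a Gaussian mollifier, the normalized count equals
$$\lim_{\delta\downarrow0}\sum_{\omega\in\mathbb Z^m}e^{-\delta|\omega|^2}e^{2\pi i\omega\cdot v}p_\omega(1/n).$$
The sign $e^{2\pi i\omega\cdot v}=\pm1$ is even in $\omega$. So each symmetric partial sum is an even polynomial in $1/n$ of degree at most $m$. These polynomials form a finite-dimensional space, which is closed under pointwise limits. $\square$

**A.2. Extrapolation.** We use the following result of [5], Section 3. There are universal constants $c,C>0$ such that every polynomial $p$ of degree at most $q$ satisfies
$$\sup_{0\le t\le c/q}|p(t)|\le C\sup_{n\ge1}|p(1/n)|.\tag{A.1}$$

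The next lemma is a quantitative version of the classical fact that a nonzero function of exponential type cannot decay exponentially along the real axis (see [9]).

**Lemma A.2.** *Fix $c_0>0$. Let $p$ be an even polynomial of degree at most $q$. Suppose that $|p(1/n)|\le2$ for all $n\ge1$, and that $|p(1/n)|\le4e^{-c_0q^2/n}$ for all $n\ge q^{23/12}$. Then*
$$|p(0)|\le Ce^{-cq^{1/12}},$$
*where $C$ and $c$ depend only on $c_0$.*

*Proof.* We may assume that $q$ is large. Put $f(w)=p(w/q^2)$ and $W=q^{1/12}$. By (A.1) and evenness, $p$ is bounded on $[-c/q,c/q]$. Bernstein's bound for the growth of a polynomial off an interval gives
$$|f(w)|\le Ce^{A|\operatorname{Im}w|}\qquad\text{for }|w|\le c'q,\tag{A.2}$$
with universal constants $A$ and $c'$.

We first pass from the points $q^2/n$ to the real axis. Let $0\le t\le W-1$, and let $P$ be the Taylor polynomial of $f$ at $t$ of degree $m=\lceil W\rceil$. By (A.2) and Cauchy's estimates on the disc of radius $W$,
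$$|f-P|\le Ce^{AW}W^{-m}\le e^{-c_0W}\qquad\text{on }[t,t+1].$$
Every point of this interval is within $2W^2/q^2\le1/(4m^2)$ of a point $q^2/n$ of the interval. By Markov's inequality for derivatives, the maximum of $|P|$ on the interval is at most twice its maximum over these points. Using evenness, we conclude that
$$|f(t)|\le Ce^{-c_0|t|}\qquad\text{for real }t\text{ with }|t|\le R:=W-1.$$

Consider $\log|f(w)|-A\operatorname{Im}w-\log C$ on the upper half-disc of radius $R$. It is subharmonic and nonpositive, and is at most $-c_0|t|$ at each point $t$ of the diameter. For $|w|=\varrho\le|t|\le R/8$, the Poisson kernel of the half-disc satisfies
$$\frac{\operatorname{Im}w}\pi\Big(\frac1{|t-w|^2}-\frac{R^2}{|R^2-tw|^2}\Big)\ge\frac{\operatorname{Im}w}{8\pi t^2}.$$
Integrating in $t$, and using evenness for the lower half-plane, we get
$$\log|f(w)|\le\log C+|\operatorname{Im}w|\Big(A-\frac{c_0}{4\pi}\log\frac R{8\varrho}\Big),\qquad|w|=\varrho.$$
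Choose $\varrho=\delta R$, with $\delta=\delta(c_0)$ so small that the bracket is at most $-1$. Averaging over the circle gives $\log|f(0)|\le\log C-2\delta R/\pi$. $\square$
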